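\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,float}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\Pr}{\mathop{\bf Pr\/}}
\newcommand{\E}{\mathop{\bf E\/}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\floatstyle{ruled}
\newfloat{algo}{tbp}{loa}
\floatname{algo}{Algorithm}

\title{Learning Overcomplete Dictionaries without Incoherence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In {\em dictionary learning} we observe random vectors $Y=AX$, where $A\in\R^{n\times m}$ is unknown and $X$ is sparse, and we want to recover $A$. With enough samples, $A$ is identifiable as soon as small sets of its columns are linearly independent. But in the overcomplete case $m>n$, accurate recovery in polynomial time has needed much more, such as incoherence, restricted isometry, or randomness in $A$. We show that robust linear independence is enough. Call $A$ {\em $(r,\gamma)$-independent} if every $r$ of its columns have least singular value at least $\gamma$.

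Our first algorithm learns {\em every} $(m^{\Omega(1)},m^{-O(1)})$-independent dictionary in polynomial time, from noisy samples with uniformly random or Bernoulli supports, at any sparsity up to a small constant times $m$. It rests on a worst-case theorem about tensors: for every such dictionary, a Khatri--Rao power of constant order has full column rank and polynomial condition number. Our second algorithm allows correlated supports. For $k$-sparse vectors with random $\pm1$ entries, it recovers $A$ exactly whenever $r\ge\poly(k,\log(m/\gamma))$. Its running time is a fixed polynomial in $m$, even if $\gamma$ is as small as $\exp(-r^{c})$ for a small constant $c>0$.
\end{abstract}

\section{Introduction}

A {\em dictionary} is a matrix $A\in\R^{n\times m}$ with unit columns, and dictionary learning asks us to find it from sparse combinations $Y=AX$ of those columns. The problem arose in the study of the visual cortex \cite{OF} and is now a basic way to extract features from data. Most applications need an {\em overcomplete} dictionary, with more columns than rows.

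Which dictionaries can be learned efficiently? If we ignore computation, the relevant condition is linear independence. All $k$-sparse vectors $X$ are determined by $AX$ exactly when every $2k$ columns are linearly independent. This is the {\em spark condition} \cite{DE}, and under it sufficiently diverse samples also determine $A$ \cite{AEB,GH}. For square dictionaries, efficient algorithms ask for nothing beyond linear independence: Spielman, Wang and Wright \cite{SWW} learn any invertible matrix.

The overcomplete case has been different. Arora, Ge and Moitra \cite{AGM} gave a polynomial-time algorithm for {\em incoherent} dictionaries, whose columns are nearly orthogonal, and left the extension to the restricted isometry property (RIP) as a major open problem. But even RIP with a small constant rules out two similar features, such as edges at nearby angles. In this paper we assume only a quantitative form of the spark condition.

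\begin{definition}[$(r,\gamma)$-independent]
Let $2\le r\le m$ and $0<\gamma\le1$. A dictionary $A$ is {\em $(r,\gamma)$-independent} if $\|Ax\|\ge\gamma\|x\|$ for every $x$ with at most $r$ nonzero entries.
\end{definition}

\noindent In the language of \cite{BCV}, $A$ has {\em robust Kruskal rank} at least $r$. If distinct columns satisfy $|\ip{A_i}{A_j}|\le\mu/\sqrt n$, then $A$ is $(\lfloor\sqrt n/2\mu\rfloor,1/2)$-independent. An RIP matrix of order $r$ is $(r,\Omega(1))$-independent. Once $\gamma$ may be inverse polynomial, the class is far larger. The columns can form tight clusters, or clusters within clusters, or all lie very near a curve. Indeed $(2k,m^{-O(1)})$-independence says only that a $k$-sparse $X$ is determined by $AX$ in the presence of inverse polynomial noise.

Our main result is that {\em every $(m^{\Omega(1)},m^{-O(1)})$-independent dictionary can be learned in polynomial time} in the standard random models for $X$. So for $m^{\Omega(1)}\le k\le cm$, where $c$ is a small constant, dictionary learning is tractable whenever sparse recovery is well posed. A second algorithm handles correlated supports, and much smaller $r$ and $\gamma$, when $X$ is sparser.

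\subsection{Related Works}

\paragraph{Algorithms for nearly orthogonal columns}
The algorithms of \cite{AGM,AAJNT,AGMM} learn incoherent dictionaries at sparsity up to about $\sqrt n$. Awasthi and Vijayaraghavan \cite{AV} allow semirandom supports, and for random supports they reach sparsity about $n^{2/3}$. Novikov and White \cite{NW} reach $n/\poly(\log n)$ for RIP dictionaries that are also incoherent and nearly tight. For square dictionaries, linear sparsity is possible \cite{SQW}.

\paragraph{Algorithms for coherent columns}
The sum-of-squares algorithms of \cite{BKS,MSS} need no incoherence and allow correlated supports. For a general dictionary, however, the exponent of their running time grows with $1/\epsilon$, where $\epsilon$ is the accuracy, and with $\log\|A\|$, where $\|A\|^2\ge m/n$. Their guarantees are thus polynomial only for constant accuracy and constant overcompleteness. Bhaskara and Tai \cite{BT} make no assumption on $A$, but they approximate the data with a larger dictionary and do not recover $A$. When $A$ is {\em known}, Chandrasekaran, Meka and Stavropoulos \cite{CMS} obtain small prediction error for ill-conditioned $A$ and random supports.

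\paragraph{Tensor methods}
Let $A^{\odot d}$ be the {\em Khatri--Rao power} of $A$, whose columns are $A_j^{\otimes d}$. If $A^{\odot d}$ is well conditioned for a constant $d$, then tensor methods solve overcomplete independent component analysis \cite{GVX} and related problems, such as learning Gaussian mixtures \cite{ABGRV}. The difficulty is to know when this hypothesis holds. It is easy to check for incoherent and RIP matrices, and Bhaskara, Charikar, Moitra and Vijayaraghavan \cite{BCMV} established bounds of this kind for randomly perturbed vectors. For worst-case vectors, the known bound is that robust Kruskal rank {\em adds} under Khatri--Rao products \cite{BCV}, which allows only $m=O(dr)$. Algorithms that reach Kruskal's uniqueness condition \cite{Siv} also work in this linear range. We show that the additive bound is far from the truth when $\gamma$ is inverse polynomial.

\subsection{Our Results}

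We give two algorithms. The first allows nearly any sparsity but needs a standard distribution on supports. The second allows correlations but needs a sparser $X$. Throughout, $n\le m$, the number $m$ is large, and the algorithms are told the numerical parameters in the theorem statements. As in \cite{AGM}, two dictionaries are {\em column-wise $\epsilon$-close} if, after reordering and changing signs, matching columns are within distance $\epsilon$.

\begin{definition}[Distribution class $\mathcal U$]\label{def:U}
Let $X_j=V_j$ for $j$ in a random set $\Omega$, and $X_j=0$ otherwise. The $V_j$ are independent of each other and of $\Omega$, have sub-Gaussian norm $O(1)$, and satisfy $\E V_j^2\ge1$. The distribution is in class $\mathcal U$ with sparsity $k\ge1$ if either
(i) the events $j\in\Omega$ are independent, with probabilities in $[1/m,k/m]$, or
(ii) $\Omega$ is a uniformly random set of size $k$ and the $V_j$ have a common symmetric law.
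\end{definition}

\begin{theorem}\label{thm:one}
For all constants $0<\alpha\le1$ and $\beta\ge0$ there are a constant $c>0$ and an algorithm with the following guarantee. Let $A$ be $(r,m^{-\beta})$-independent with $r\ge m^\alpha$, and let $X$ have an unknown distribution in $\mathcal U$ with sparsity $k\le cm$. The algorithm receives samples $AX+g$, where $g\sim N(0,\sigma^2I)$ is independent noise and $\sigma\ge0$. It uses $\poly(m,1+\sigma,1/\epsilon)$ samples and time, and with probability at least $9/10$ it returns a dictionary that is column-wise $\epsilon$-close to $A$.
\end{theorem}

\paragraph{Remark:} When $m=\poly(n)$ this covers every RIP dictionary of order $n^{\Omega(1)}$, with any RIP constant bounded away from $1$. The sparsity may even exceed $r$. The exponent of the running time depends on $\alpha$ and $\beta$, and our bound on it is at least exponential in $1/\alpha$.

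\medskip
The new ingredient in Theorem~\ref{thm:one} is a deterministic statement.

\begin{theorem}\label{thm:power}
Let $A$ be $(r,\gamma)$-independent. Put $Q=2m/\gamma$,
\[
\lambda=\Big\lceil\frac{8\log Q}{\log r}\Big\rceil,\qquad h=\Big\lceil\frac{2\log m}{\log r}\Big\rceil-2,\qquad d=(1+\lambda)^h .
\]
Then $\|\sum_j c_jA_j^{\otimes d}\|\ge Q^{-d}\|c\|_\infty$ for all $c\in\R^m$. In particular, if $r\ge m^\alpha$ and $\gamma\ge m^{-\beta}$, then $d\le(9(\beta+2)/\alpha)^{2/\alpha}$, and $A^{\odot d}$ has full column rank and condition number $\poly(m)$.
\end{theorem}

\paragraph{Remark:} The order $d$ must depend on $\gamma$. If $A_j$ is proportional to $(1,z_j,\dots,z_j^{n-1})$ for distinct reals $z_j$, then every $n$ columns are linearly independent, yet $A^{\odot d}$ has rank at most $d(n-1)+1$.

\medskip
For correlated supports we use the bounded moments model of \cite{AGM}, in the case of $\pm1$ values on which the proofs there focus.

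\begin{definition}[Distribution class $\Gamma(k,\Lambda,\ell)$]
A random vector $X\in\{0,\pm1\}^m$ with support $\Omega$ is in this class if
(i) $|\Omega|\le k$, and given $\Omega$ the signs are independent and uniform;
(ii) $\Pr[j\in\Omega]\ge k/(\Lambda m)$ for all $j$; and
(iii) $\Pr[J\subseteq\Omega]\le(\Lambda k/m)^{|J|}$ whenever $|J|\le\ell$.
\end{definition}

\begin{theorem}\label{thm:two}
There are a universal constant $C_0$ and an algorithm with the following guarantee. Let $A$ be $(r,\gamma)$-independent and let $X$ have an unknown distribution in $\Gamma(k,\Lambda,\ell)$, where
\[
r\ge\big(\Lambda k\log(m/\gamma)\big)^{C_0}\qquad\text{and}\qquad \ell\ge C_0\log m/\log r .
\]
The algorithm uses at most $m^{C_0}$ samples $Y=AX$ and operations on real numbers. With probability at least $9/10$ it returns $A$ exactly, up to the order and signs of the columns.
\end{theorem}

\paragraph{Remark:} Here $r$ can be polylogarithmic in $m$, and $1/\gamma$ can be exponential in a small power of $r$. If $r=m^{\Omega(1)}$ then $\ell$ is a constant, as in \cite{AGM}. Our $C_0$ is large, so for incoherent dictionaries \cite{AGM} allows a larger $k$.

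\subsection{Proof Outline}

\noindent{\bf Tensor Powers:} A linear functional may vanish on only about $r$ columns, which is why exact Kruskal rank only adds. But robust independence gives a functional that is large on one column and {\em small} on all but a $1/\sqrt r$ fraction of them. A constant power of this functional makes the small values negligible, and a constant number of such steps leaves only $r$ columns (Section~\ref{sec:power}). The method of moments then gives Theorem~\ref{thm:one} (Section~\ref{sec:moments}).

\medskip\noindent{\bf Encoding:} With correlated supports, the moments no longer yield a low-rank tensor. Without incoherence, inner products no longer reveal shared columns. We instead learn a nonlinear map that turns a vector into a short set of symbols and a tiny residual, and that is {\em additive} on most sparse combinations (Section~\ref{sec:encode}). If many residuals are large in some direction, we project that direction out. If only a few are, we find a threshold whose crossings are nearly always caused by a single column, and record each crossing with a symbol.

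\medskip\noindent{\bf Merging and Recovery:} Next we merge symbols that occur together more often than chance explains (Section~\ref{sec:merge}). When no merge is left, almost every column has one symbol of its own, since otherwise too many columns would lie near a low-dimensional subspace. Regression then gives most columns exactly, and triples of samples give the rest (Section~\ref{sec:recover}).

\medskip
Several devices are borrowed. Greedy use of sample residuals appears in \cite{BT}, and a separate treatment of a few bad directions in \cite{CMS}. Random thresholds are standard in metric partitioning \cite{CKR}. Merging resembles byte-pair encoding \cite{Gage}. Our way of weighing families of sets comes from the study of thresholds \cite{Tal}, and the use of pairs and triples of samples with a common column comes from \cite{AGM}.

\medskip\noindent{\bf NOTATION:} $A_j$ is the $j$th column of $A$, $e_j$ is the $j$th coordinate vector, and $\Omega$ is the support of $X$. For vectors and tensors, $\|\cdot\|$ is the Euclidean norm. Logarithms are in base $2$. ``With high probability'' means with probability $1-\exp(-m^{\Omega(1)})$.

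\section{Tensor Powers of the Dictionary}\label{sec:power}

We first find the functional described above. It matters that the lemma allows arbitrary weights on the columns, and that it is free to choose the column on which the functional is large.

\begin{lemma}\label{lem:peak}
Let $A$ be $(r,\gamma)$-independent, let $S\subseteq[m]$, and let $\omega_j\in[0,1]$, $j\in S$, have maximum $1$. There is a vector $u$ with $\|u\|\le\sqrt m/\gamma$ such that, of the numbers $v_j=\omega_j\ip{u}{A_j}$, one equals $1$ and at most $\max(r,|S|/\sqrt r)$ exceed $\delta=r^{-1/4}$ in absolute value.
\end{lemma}

\begin{proof}
If fewer than $r$ weights exceed $\delta$, take $u=A_i$ where $\omega_i=1$.

Otherwise let $B$ be the matrix with columns $\omega_jA_j$, $j\in S$. It has $r$ columns whose least singular value is at least $\delta\gamma$, so its own $r$th singular value is at least $\delta\gamma$. Let $P$ be the orthogonal projection of $\R^S$ onto the span of the top $r$ right singular vectors of $B$. Since $P$ has trace $r$, some $i$ has $P_{ii}\ge r/|S|$. Set $v=Pe_i/P_{ii}$. Then $v_i=1$ and $\|v\|^2=1/P_{ii}\le|S|/r$. Hence at most $|S|/(r\delta^2)=|S|/\sqrt r$ entries of $v$ exceed $\delta$ in absolute value. Finally, $v$ is in the range of $P$, so $v=B^Tu$ for some $u$ with $\|u\|\le\|v\|/(\delta\gamma)\le\sqrt m/\gamma$.
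\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
Let $d_i=(1+\lambda)^i$ and $s_i=r^{1+i/2}$. We show by induction on $i$ that
\begin{equation}\label{eq:ind}
\Big\|\sum_jc_jA_j^{\otimes d_i}\Big\|\ge Q^{-d_i}\|c\|_\infty\quad\text{whenever $c$ has at most $s_i$ nonzero entries.}
\end{equation}
The case $i=0$ follows from independence, and the case $i=h$ is the theorem because $s_h\ge m$.

Suppose that (\ref{eq:ind}) holds for $i$. Let $c$ have support $S$ with $|S|\le s_{i+1}$, and let $\|c\|_\infty=1$. Put $t=\lambda d_i$ and apply Lemma~\ref{lem:peak} with $\omega_j=|c_j|^{1/t}$. Contracting $t$ modes of $\mathcal T=\sum_jc_jA_j^{\otimes d_{i+1}}$ with $u$ gives
\[
\mathcal T'=\sum_{j\in S}c_j\ip u{A_j}^tA_j^{\otimes d_i}=\sum_{j\in S}\mathrm{sign}(c_j)\,v_j^t\,A_j^{\otimes d_i}.
\]
At most $s_i$ terms have $|v_j|>\delta$, and one of them has $v_j=1$. By (\ref{eq:ind}) their sum has norm at least $Q^{-d_i}$. The sum of the other terms has norm at most $mr^{-t/4}\le mQ^{-2d_i}\le Q^{-d_i}/2$. Therefore
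\[
\|\mathcal T\|\ge\|\mathcal T'\|/\|u\|^t\ge\tfrac12Q^{-d_i}(\gamma/\sqrt m)^t\ge Q^{-d_{i+1}},
\]
which completes the induction. For the last sentence of the theorem, note that $1+\lambda\le9(\beta+2)/\alpha$ and $h\le2/\alpha$, and that the singular values of $A^{\odot d}$ lie in $[Q^{-d}/\sqrt m,\sqrt m]$.
\end{proof}

\section{Recovering the Dictionary from Moments}\label{sec:moments}

Given Theorem~\ref{thm:power}, the proof of Theorem~\ref{thm:one} follows standard lines. We use the stability of simultaneous diagonalization.

\begin{theorem}[{\cite[Theorem 2.3]{BCMV}; see also \cite{GVX}}]\label{thm:jennrich}
Let $\mathcal T=\sum_{j=1}^mu_j\otimes v_j\otimes z_j$, where all the vectors have dimension at most $N$ and norm in $[1/\kappa,\kappa]$. Suppose that the matrices with columns $u_j$ and $v_j$ have full column rank and condition number at most $\kappa$, and that the vectors $\pm z_j/\|z_j\|$ are at distance at least $1/\kappa$ from one another. Given $\mathcal T$ with entrywise error at most $\epsilon/\poly(\kappa,N)$, a polynomial-time algorithm returns all $m$ rank-one terms to within $\epsilon$, with probability at least $0.99$.
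\end{theorem}

\begin{corollary}\label{cor:tensor}
Let $A$ be as in Theorem~\ref{thm:one} and $d$ as in Theorem~\ref{thm:power}, and let $m^{-O(1)}\le|w_j|\le m^{O(1)}$. Given $\sum_jw_jA_j^{\otimes(2d+2)}$ to within $\epsilon/\poly(m)$, we can find a dictionary column-wise $\epsilon$-close to $A$ in polynomial time, with probability at least $0.99$.
\end{corollary}

\begin{proof}
Take $u_j=v_j=A_j^{\otimes d}$ and $z_j=w_jA_j^{\otimes2}$. Independence gives $1-|\ip{A_i}{A_j}|\ge\gamma^2$ for $i\ne j$, so $\|A_i^{\otimes2}\pm A_j^{\otimes2}\|\ge\gamma$. Thus Theorem~\ref{thm:jennrich} applies with $\kappa=\poly(m)$. Given $w_jA_j^{\otimes(2d+2)}$ to within $\epsilon'$, the top left singular vector of its $n\times n^{2d+1}$ flattening is within $O(\epsilon'/|w_j|)$ of $\pm A_j$.
\end{proof}

Theorem~\ref{thm:one} follows from this corollary and the next lemma, applied with $s=2d+2$.

\begin{lemma}
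For each even constant $s$ there is $c>0$ such that the following holds if $X$ is in $\mathcal U$ with sparsity $k\le cm$. From $\poly(m,1+\sigma,1/\epsilon)$ samples we can compute, with probability at least $0.99$, a tensor within $\epsilon$ of $\sum_jw_jA_j^{\otimes s}$, for some weights $1/(2m)\le w_j\le O(1)$.
\end{lemma}

\begin{proof}
By Chebyshev's inequality, we can estimate the moments of $AX+g$ of order at most $s$ to any inverse polynomial accuracy. The identity $\E e^{\ip u{AX}}=e^{-\sigma^2\|u\|^2/2}\E e^{\ip u{AX+g}}$ then gives the moments of $AX$.

In case (i) of Definition~\ref{def:U}, let $p_j=\Pr[j\in\Omega]$. The $s$th cumulant tensor of $AX$ is a fixed polynomial in the moments. It equals $\sum_jw_jA_j^{\otimes s}$, where
\[
w_j=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\;p_j^{|\pi|}\prod_{B\in\pi}\E V_j^{|B|}
\]
and $\pi$ ranges over the partitions of $[s]$. By H\"older's inequality, each product is at most $\E V_j^s$ in absolute value. So $w_j=p_j\E[V_j^s](1+O_s(c))$, which lies in the stated range when $c$ is small.

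In case (ii), let $\mu_a=\E V_1^a$ and $P_a(u)=\sum_j\ip u{A_j}^a$. Let $p_b\le(k/m)^b$ be the known probability that $\Omega$ contains $b$ given indices. Fix an even $a\le s$. If the pattern of equalities among $j_1,\dots,j_a$ is the partition $\pi$ of $[a]$, then $\E[X_{j_1}\cdots X_{j_a}]=M_\pi:=p_{|\pi|}\prod_{B\in\pi}\mu_{|B|}$. Define numbers $\lambda_\pi$ by requiring that $M_\pi$ be the sum of $\lambda_{\pi'}$ over all refinements $\pi'$ of $\pi$, including $\pi$ itself. Then
\begin{equation}\label{eq:mom}
\E\ip u{AX}^a=\sum_\pi\lambda_\pi\prod_{B\in\pi}P_{|B|}(u).
\end{equation}
If $\pi$ has a block of odd size then $\lambda_\pi=0$. If $\pi$ has at least two blocks then $\lambda_\pi$ is a known polynomial in $\mu_2,\dots,\mu_{a-2}$. By M\"obius inversion, the coefficient of the one-block partition is
\[
\lambda^{(a)}=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\,M_\pi=\frac km\,\mu_a(1+O_s(c))\ge\frac1{2m}.
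\]
Suppose we know $\mu_b$ and $P_b$ for all even $b<a$. Then (\ref{eq:mom}) gives the polynomial $\lambda^{(a)}P_a$. The columns are unit vectors, so applying the Laplacian $a/2$ times yields the number $a!\,m\lambda^{(a)}$. This determines $\lambda^{(a)}$, and hence $P_a$ and $\mu_a$.

After $s/2$ rounds we have $P_s$, which is the required tensor with $w_j=1$. Each round evaluates polynomials of constant degree with polynomially bounded coefficients and arguments, and divides by numbers that are at least $1/(2m)$. So errors grow by only a polynomial factor.
\end{proof}

\section{Encoding the Samples}\label{sec:encode}

The rest of the paper proves Theorem~\ref{thm:two}. Let $K=\lfloor r^{1/300}\rfloor$. By taking $C_0$ large, we may assume that $K$ exceeds any given constant and that $k$, $\Lambda^2$ and $\log(m/\gamma)$ are at most $K/100$. Set
\[
p=\frac k{\Lambda m},\quad q=\frac{2\Lambda k}m,\quad\eta=K^{-20},\quad T=K^7,\quad t=K^{60},\quad\theta=K^{-68},\quad D=K^{208},
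\]
and $\ell_0=\lceil5\log m/\log K\rceil$. We will freely use the bounds
\[
m\ge r\ge K^{300},\qquad \frac qp\le\frac K{50},\qquad\frac1{Km}\le p\le\frac Km,\qquad q\le\frac{K^2}m,\qquad\ell_0+1\le\min(\ell,K).
\]

Our algorithms often compare the probability $P$ of an observable event with a threshold $x\ge m^{-2}$. The {\em test $P\ge x$} runs $m^3$ trials on fresh samples and passes if the observed frequency is at least $3x/4$. With high probability it passes if $P\ge x$ and fails if $P<x/2$. We make polynomially many tests and assume that all of them behave in this way.

\subsection{Encoders and Clean Supports}

An {\em encoder} is a list of rules acting on a state $(R,C)$. The {\em residual} $R$ is a vector in $\R^n$, and the {\em code} $C$ is a set of signed symbols $\pm\sigma$. A code {\em uses} $\sigma$ if it contains $\sigma$ or $-\sigma$; it never contains both. There are four kinds of rule, in which $a$ is a unit vector and $\tau>0$.

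\begin{itemize}\itemsep0pt
\item {\sc Reset}$(\tau)$: if $\|R\|>\tau$, replace $R$ by $0$.
\item {\sc Project}$(a)$: replace $R$ by $R-\ip Raa$.
\item {\sc Cut}$(a,\tau)$, with a new symbol $\sigma$: if $|\ip Ra|\ge\tau$, the rule {\em fires}. It adds $x\sigma$ to $C$ and replaces $R$ by $R-x\tau a$, where $x$ is the sign of $\ip Ra$. We define $b_\sigma=\tau a$.
\item {\sc Merge}$(L)$, with a new symbol $\sigma$: if $xL\subseteq C$ for a sign $x$, replace $xL$ by $x\sigma$. Here $L$ is a set of at least two signed symbols. We define $b_\sigma=\sum_{\sigma'\in L}b_{\sigma'}$.
\end{itemize}
We put $b_{-\sigma}=-b_\sigma$, and let $\cV$ be the span of the vectors in the {\sc Project} rules. On input $y$, the encoder starts from $(y,\emptyset)$, applies its rules in order, and ends in a state $(R(y),C(y))$. Negating the input negates this state. We write $W_j=R(A_j)$ and $C_j=C(A_j)$; the algorithm does not know these.

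\begin{definition}
A set $S\subseteq[m]$ is {\em additive} if no symbol is used by two of the codes $C_j$, $j\in S$, and every $y=\sum_{j\in S}x_jA_j$ with $x\in\{\pm1\}^S$ satisfies
\[
R(y)=\sum_{j\in S}x_jW_j\qquad\text{and}\qquad C(y)=\bigcup_{j\in S}x_jC_j .
\]
\end{definition}

In the analysis we maintain a growing family $\cB$ of {\em bad sets}, which are nonempty subsets of $[m]$ of size at most $\ell_0$. Its {\em weight} is $w(\cB)=\sum_{B\in\cB}q^{|B|}$. Likewise, a set $J$ of indices or symbols has weight $q|J|$.

\begin{definition}
An index $j$ is {\em lost} if $\sum_{B\in\cB:\,j\in B}q^{|B|-1}\ge K^{-2}$, and {\em live} otherwise. A set is {\em clean} if it consists of at most $2k$ live indices and contains no bad set.
\end{definition}

In particular, $j$ is lost if $\{j\}$ is bad. For a decreasing scale $\rho$, we maintain two invariants:
\begin{itemize}\itemsep0pt
\item[(I1)] Every clean set is additive.
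\item[(I2)] Every live $j$ has $\|W_j\|\le\rho$ and $A_j-W_j-\sum_{\sigma\in C_j}b_\sigma\in\cV$.
\end{itemize}
They hold for the empty encoder, with $\cB=\emptyset$ and $\rho=1$.

\paragraph{Truncation.} We will sometimes declare bad a family of subsets, of any size, of a set $J$ of weight at most $1/K$. We then replace its members of size greater than $\ell_0$ by all the $\ell_0$-element subsets of $J$. A set that contains no member of the new family contains no member of the old one. The extra weight is at most $K^{-\ell_0}\le m^{-5}$.

\begin{claim}\label{cl:clean}
Suppose that $w(\cB)\le\eta$.
\begin{enumerate}\itemsep0pt
\item[(a)] The lost indices have weight at most $K^3\eta$, and $\Pr[\Omega\text{ is not clean}]\le2K^3\eta$.
\item[(b)] If $j\notin B$ and $|B|\le\ell_0$, then $\Pr[B\subseteq\Omega\mid j\in\Omega]\le K(q/2)^{|B|}$.
\item[(c)] If $j$ is live, then $\Pr[\Omega\text{ is not clean}\mid j\in\Omega]\le2/K$.
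\end{enumerate}
\end{claim}

\begin{proof}
The lost indices have weight at most $K^2\sum_{B\in\cB}|B|q^{|B|}\le K^3\eta$, and a union bound gives the rest of (a). The probability in (b) is at most $(q/2)^{|B|+1}/p$. For (c), apply (b) to the bad sets containing $j$ (with $j$ removed), to the other bad sets, and to the lost indices. The total is at most $K(K^{-2}+\eta+K^3\eta)\le2/K$.
\end{proof}

For a unit vector $a$, let $h_a(s)=\Pr[|\ip{R(Y)}a|\ge s]$, where $R$ refers to the current encoder. These tail probabilities can be tested, and they control the unknown vectors $W_j$.

\begin{claim}\label{cl:tail}
Suppose that (I1) holds and $w(\cB)\le\eta$. For every live $j$ and unit vector $a$,
\[
\Pr\big[j\in\Omega,\ \Omega\text{ is clean},\ |\ip{R(Y)}a|\ge|\ip{W_j}a|\big]\ge p/4 .
\]
Consequently, the live indices with $|\ip{W_j}a|\ge s$ have weight at most $K^2h_a(s)$.
\end{claim}

\begin{proof}
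Fix a clean support containing $j$, and all the signs except $X_j$. By additivity, at least one value of $X_j$ gives $|\ip{R(Y)}a|\ge|\ip{W_j}a|$. Claim~\ref{cl:clean}(c) now gives the first statement. A support has at most $k$ indices, so summing over $j$ shows that there are at most $4kh_a(s)/p$ indices as in the second statement.
\end{proof}

\subsection{Shrinking the Residuals}

\begin{algo}[ht]
\caption{{\sc Encode}}\label{alg:encode}
\small Start with the empty encoder. For $\rho=1,\frac12,\frac14,\dots$, as long as $\rho>\gamma/m$:
\begin{enumerate}\itemsep0pt
\item Append {\sc Reset}$(K\rho)$.
\item Draw $m^3$ fresh samples. For each nonzero residual $R(Y)$, put $a=R(Y)/\|R(Y)\|$ and test $h_a(\rho/K)\ge p/4$. If no test passes, move to the next $\rho$. Otherwise fix an $a$ that passes.
\item If the test $h_a(\theta\rho)\ge\theta$ passes, append {\sc Project}$(a)$ and return to Step 2.
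\item Otherwise let $u=\rho/K^2$, and find the least integer $i\ge1$ for which the test $h_a(iu)\ge8\theta2^{-i}$ passes. Draw $\tau$ uniformly from $[(i-1)u,iu]$, append {\sc Cut}$(a,\tau)$, and return to Step 2.
\end{enumerate}
\end{algo}

\begin{theorem}\label{thm:encode}
With probability at least $0.99$, the output of {\sc Encode} satisfies (I1) and (I2) with $\rho=\gamma/m$, for a family $\cB$ of weight at most $\eta/2$.
\end{theorem}

We first bound the size of the encoder. To a cut made in Step 4 we assign the {\em rate} $f=4\theta2^{-i}$.

\begin{lemma}\label{lem:size}
In Step 4 we always have $3\le i\le K$. The output of {\sc Encode} has at most $m^2$ rules, and $\dim\cV\le D$. Every code has at most $T$ elements, the rates of the cuts sum to at most $T$, and each symbol is used by $C(Y)$ with probability at most $\theta$.
\end{lemma}

\begin{proof}
In Step 4 we know that $h_a(Ku)\ge p/8$ and $h_a(\theta\rho)<\theta$. Let $I=\lceil\log(8/p)\rceil\le K$. Then $h_a(Iu)\ge2^{-I}$, so $i\le I$. Also $f\le h_a(iu)<\theta$, so $i\ge3$. Hence $\tau\ge2u\ge\theta\rho$, and the cut fires on $Y$ with probability between $f$ and $\theta$.

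At scale $\rho$, every residual starts with squared norm at most $K^2\rho^2$, and no rule increases it. A cut that fires lowers it by at least $\tau^2\ge\rho^2/K^4$. There are at most $K$ scales, so at most $K^7=T$ cuts fire on any input. Taking expectations, the rates sum to at most $T$. Each rate is at least $\theta p/4$, so there are at most $4T/(\theta p)\le m^2/2$ cuts.

A projection lowers $\E\|R(Y)\|^2$ by at least $\theta^3\rho^2/2$. So there are at most $2K^3/\theta^3\le D$ projections in all.
\end{proof}

The next lemma is the heart of the analysis. Below the threshold, the tail of $\ip{R(Y)}a$ lies under the curve $8\theta2^{-i}$, and at the threshold it nearly meets that curve. So crossing the threshold with several columns costs extra factors of $\theta$, compared with crossing it with one.

\begin{lemma}\label{lem:cut}
Suppose that (I1), (I2) and $w(\cB)\le\eta$ hold before a cut of rate $f$. Then we can restore (I1) and (I2) by adding bad sets whose expected weight, over the choice of $\tau$, is at most $K^7\theta f+m^{-5}$.
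\end{lemma}

\begin{proof}
Let $\xi_j=|\ip{W_j}a|$. Call a live index {\em big} if $\xi_j\ge\theta\rho$, and put $\Delta=K\theta\rho\le u$. We declare bad
\begin{itemize}\itemsep0pt
\item[(1)] each live singleton $\{j\}$ with $|\xi_j-\tau|\le\Delta$, and
\item[(2)] each set $B$ of at least two big indices with $\sum_{j\in B}\xi_j\ge(i-2)u$.
\end{itemize}
Let $S$ remain clean and let $y=\sum_{j\in S}x_jA_j$. Before the cut, $\ip{R(y)}a=\sum_{j\in S}x_j\ip{W_j}a$. The indices that are not big contribute at most $2k\theta\rho\le\Delta$ to this sum, and the cut does not fire on their columns. If $S$ has no big index, or has at least two, then $\sum_{j\in S}\xi_j<(i-1)u\le\tau$. The cut then fires neither on $y$ nor on any $A_j$ with $j\in S$. If $S$ has exactly one big index $j$, then $|\xi_j-\tau|>\Delta$. The cut then fires on $y$ exactly when it fires on $x_jA_j$, and with the same sign. This proves (I1). A cut preserves (I2) by the definition of $b_\sigma$.

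It remains to bound the weight. By Claim~\ref{cl:tail}, the bound $h_a(\theta\rho)<\theta$ and the minimality of $i$,
\begin{equation}\label{eq:tail}
q\cdot\#\{\text{big }j:\ \xi_j\ge i'u\}\le8K^2\theta2^{-i'}\qquad\text{for }i'=0,1,\dots,i-1 .
\end{equation}
An index of type (1) has $\xi_j\ge(i-2)u$, and such indices have weight at most $8K^2f$. Each is declared bad with probability at most $2\Delta/u=2K^3\theta$. So type (1) has expected weight at most $16K^5\theta f$.

For type (2), put $z_j=\min(\xi_j/u,\,i-2)$ and $M=q\sum_{j\text{ big}}2^{z_j}$. Grouping the indices by $\lfloor z_j\rfloor$ and using (\ref{eq:tail}) gives $M\le16K^3\theta\le1$. Every set $B$ of type (2) has $\sum_{j\in B}z_j\ge i-2$. So these sets have total weight at most
\[
2^{2-i}\sum_{B}\prod_{j\in B}q2^{z_j}\le2^{2-i}\sum_{s\ge2}\frac{M^s}{s!}\le2^{2-i}M^2\le256K^6\theta f .
\]
The big indices have weight at most $1/K$, so truncation adds at most $m^{-5}$.
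\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:encode}]
We follow the algorithm until it ends or $w(\cB)$ first exceeds $\eta$. Projections are linear and do not increase norms, so they preserve both invariants. A reset does not affect any clean set, whose residual has norm at most $2k\rho$. Cuts are handled by Lemma~\ref{lem:cut}.

We must check that (I2) survives when $\rho$ is halved. Suppose some live $j$ has $\|W_j\|>\rho/2$, and apply Claim~\ref{cl:tail} in the direction of $W_j$. With probability at least $p/4$, a sample has $|\ip{R(Y)}{W_j}|\ge\rho^2/4$ and $\|R(Y)\|\le k\rho$. With high probability, Step 2 draws such a sample. Its direction $a$ has $|\ip{W_j}a|\ge\rho/(4k)\ge\rho/K$, so $h_a(\rho/K)\ge p/4$ by Claim~\ref{cl:tail} again. Hence the algorithm stays at the current scale.

By Lemmas~\ref{lem:size} and~\ref{lem:cut}, the expected total weight added is at most $K^7\theta T+m^{-3}\le\eta/1000$. Markov's inequality completes the proof.
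\end{proof}

\section{Merging the Symbols}\label{sec:merge}

The code of a clean sample is now the disjoint union of the codes of its columns, but we do not know how to split it. We therefore look for sets of symbols that occur together because of a single column. Let $Y^{(1)},\dots,Y^{(t)}$ be independent samples, and define
\[
f(L)=\Pr[L\subseteq C(Y)]\qquad\text{and}\qquad F(L)=\Pr\big[L\subseteq C(Y^{(1)})\cup\dots\cup C(Y^{(t)})\big].
\]
Pooling $t$ samples makes a single cause about $t$ times as likely, but it makes a coincidence of two causes about $t^2$ times as likely. The algorithm uses the intermediate factor $t^{3/2}$.

\begin{algo}[ht]
\caption{{\sc MergeSymbols}, \textbf{Input:} the output of {\sc Encode}}\label{alg:merge}
\small
\begin{enumerate}\itemsep0pt
\item Draw $m^4$ fresh pairs $Y,Y'$, and list the sets $L=C(Y)\cap C(Y')$ with $|L|\ge2$.
\item Look for a listed $L$ such that the test $f(L)\ge p/4$ passes and the test $F(L)\ge t^{3/2}p$ fails.
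\item If there is one, append {\sc Merge}$(L)$ and return to Step 1. Otherwise stop.
\end{enumerate}
\end{algo}

\begin{theorem}\label{thm:merge}
Suppose that the conclusion of Theorem~\ref{thm:encode} holds. With high probability, the output of {\sc MergeSymbols} satisfies (I1) for a family $\cB$ of weight at most $\eta$. Moreover, the code of each live index has exactly one element, and different live indices use different symbols.
\end{theorem}

Merges preserve (I2), the bound $T$ on the size of a code, and the bound $\theta$ on the probability that a symbol is used. Each merge lowers $\E|C(Y)|$ by at least $p/8$, so there are at most $8T/p\le m^2$ of them.

For a set $L$ of at most $T$ signed symbols, let $J(L)$ be the set of live indices whose codes use a symbol that $L$ uses. Suppose that (I1) holds and $w(\cB)\le\eta$. For live indices $j$ using a fixed symbol, the events ``$j\in\Omega$ and $\Omega$ is clean'' are disjoint. Each has probability at least $p/2$ and implies that $C(Y)$ uses the symbol. Hence
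\begin{equation}\label{eq:J}
q|J(L)|\le2T\theta q/p\le K^{-60}.
\end{equation}

\begin{lemma}\label{lem:merge}
Suppose that (I1) and $w(\cB)\le\eta$ hold before {\sc Merge}$(L)$ is appended. Then we can restore (I1) by adding bad sets of weight at most $8K^2p/\sqrt t+m^{-5}$.
\end{lemma}

\begin{proof}
Declare bad each set $B\subseteq J(L)$ with $|B|\ge2$ for which there are signs $x_j$ such that the sets $x_jC_j\cap L$, $j\in B$, are nonempty and partition $L$. Let $S$ remain clean. If $L$ or $-L$ is contained in $\bigcup_{j\in S}x_jC_j$, then it is contained in a single $x_jC_j$. So $S$ is still additive after the merge.

For $P\subseteq L$, let $g(P)=\Pr[C(Y)\cap L=P]$. For nonempty $P$, let $\nu(P)$ be the number of pairs $(j,x)$ such that $j$ is live, $x=\pm1$ and $xC_j\cap L=P$. For each such pair, consider the event that $X_j=x$, $\Omega$ is clean, and $\Omega\cap J(L)=\{j\}$. By Claim~\ref{cl:clean} and (\ref{eq:J}), it has probability at least $p/4$. These events are disjoint and imply $C(Y)\cap L=P$. Therefore $q\nu(P)\le Kg(P)$.

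Now fix a partition $\pi$ of $L$. Consider the event that exactly $|\pi|$ of the $t$ pooled codes meet $L$, and that their intersections with $L$ are the blocks of $\pi$. These events are disjoint for different $\pi$. Since $|\pi|\le T\le t/2$ and $g(\emptyset)^t\ge1-tT\theta\ge1/2$, we obtain
\[
F(L)\ge\frac12\sum_\pi(t/2)^{|\pi|}\prod_{P\in\pi}g(P).
\]
So the new bad sets have weight at most
\[
\sum_{|\pi|\ge2}\ \prod_{P\in\pi}q\nu(P)\le\sum_{|\pi|\ge2}K^{|\pi|}\prod_{P\in\pi}g(P)\le2\Big(\frac{2K}t\Big)^2F(L)\le\frac{8K^2p}{\sqrt t}.
\]
Truncation adds at most $m^{-5}$.
\end{proof}

So far we have not used the independence of $A$. It enters through the following claim.

\begin{claim}\label{cl:near}
Let $U$ be a subspace of dimension at most $s$, where $2(s+1)\le r$. At most $s$ columns are within $\gamma/m$ of $U$. Also, there are at most $s$ disjoint pairs $\{i,j\}$ for which $A_i+A_j$ or $A_i-A_j$ is within $2\gamma/m$ of $U$.
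\end{claim}

\begin{proof}
Given $s+1$ such vectors of either kind, some combination of them with a unit coefficient vector has zero projection onto $U$. Its norm is at most $2\gamma\sqrt{s+1}/m<\gamma$. But it equals $Ax$ for an $r$-sparse $x$ with $\|x\|\ge1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:merge}]
By Lemma~\ref{lem:merge}, the merges add total weight at most $64K^2T/\sqrt t+m^{-3}\le\eta/4$. So (I1), (I2) and $w(\cB)\le3\eta/4$ hold throughout.

In any round, let $j$ be live with $|C_j|\ge2$. Consider the event that $X_j=X'_j=1$, both supports are clean, and $\Omega'\cap J(C(Y))=\{j\}$. By Claim~\ref{cl:clean} and (\ref{eq:J}) it has probability at least $p^2/16$, and it implies $C(Y)\cap C(Y')=C_j$. So $C_j$ is listed with high probability. Also $f(C_j)\ge p/4$. Hence, when the algorithm stops, every $j$ in the set $J^*=\{\text{live }j:|C_j|\ge2\}$ has $F(C_j)\ge t^{3/2}p/2$.

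To bound $|J^*|$, imagine drawing $D$ independent groups of $t$ samples, and let $\mathcal S$ be the union of all their codes. Since $Dt^{3/2}p\le1$, each $j\in J^*$ satisfies
\[
\Pr[C_j\subseteq\mathcal S]\ge1-(1-t^{3/2}p/2)^D\ge Dt^{3/2}p/4 .
\]
If $C_j\subseteq\mathcal S$, then (I2) puts $A_j$ within $\gamma/m$ of $\cV+\mathrm{span}\{b_\sigma:\sigma\in\mathcal S\}$. This subspace has dimension at most $2DtT=2K^{275}$. By Claim~\ref{cl:near}, at most $2DtT$ indices of $J^*$ have $C_j\subseteq\mathcal S$, whatever the samples are. Taking expectations gives $|J^*|\le8T/(p\sqrt t)$, so $J^*$ has weight at most $K^{-22}$.

Finally, apply Claim~\ref{cl:near} to $\cV$. At most $D$ live indices have an empty code. If two live indices have one-element codes that use the same symbol, then the sum or difference of their columns is within $2\gamma/m$ of $\cV$. A group of $g\ge2$ indices contains at least $g/3$ disjoint pairs, so there are at most $3D$ indices of this kind. We declare all these indices, and those in $J^*$, to be bad singletons. The added weight is at most $K^{-22}+4Dq\le\eta/4$.
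\end{proof}

\section{Recovering the Dictionary Exactly}\label{sec:recover}

Fix an encoder and a family $\cB$ as in Theorem~\ref{thm:merge}. We identify each live index $j$ with its symbol. Negating columns of $A$ does not change the distribution of $Y$, so we may assume that $C_j=\{+j\}$. Let $\Sigma$ be the set of all symbols, and let $Z(y)\in\{0,\pm1\}^\Sigma$ be the signed indicator vector of $C(y)$. Then
\begin{equation}\label{eq:Z}
Z(Ax)=x\qquad\text{for every $x\in\{0,\pm1\}^m$ with clean support.}
\end{equation}
So we can read off the coefficients of most samples, although we cannot yet tell which ones.

\begin{algo}[ht]
\caption{{\sc Recover}, \textbf{Input:} the output of {\sc MergeSymbols}}\label{alg:recover}
\small
\begin{enumerate}\itemsep0pt
\item Let $\Sigma_0$ be the set of symbols $\sigma$ that pass the test $\Pr[Z_\sigma(Y)\ne0]\ge p/2$.
\item Draw $m^5$ fresh samples and find $H\in\R^{n\times\Sigma}$ minimizing $\sum_s\|Y^{(s)}-HZ(Y^{(s)})\|_1$.
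\item Define $\Dec(y)=Z(y)$ if $Z(y)$ is $2k$-sparse, is supported in $\Sigma_0$, and satisfies $HZ(y)=y$. Otherwise leave $\Dec(y)$ undefined.
\item Draw $m^5$ fresh triples $Y,Y',Y''$. Whenever $\Dec(Y-Y')$ and $\Dec(Y-Y'')$ are both defined, let $z$ keep the entries on which they agree and be zero elsewhere. If $v=Y-Hz$ is nonzero, make it a {\em candidate}.
\item Let $N=\lfloor1/(K^3q)\rfloor$. For each candidate $v$, draw $\lceil4N/p\rceil$ fresh samples. Greedily choose a maximal collection of them for which the vectors $\Dec(Y-v)$ are defined and have pairwise disjoint supports. Accept $v$ if the collection has at least $N/K$ members.
\item Output the accepted candidates, removing repetitions up to sign.
\end{enumerate}
\end{algo}

\subsection{Finding Most of the Columns}

Call a symbol $\sigma$ {\em spoiled} if $\Pr[\Omega\text{ is not clean},\ Z_\sigma(Y)\ne0]>p/K^2$. Codes have at most $T$ elements, so by Claim~\ref{cl:clean}(a) there are at most $2K^5T\eta/p$ spoiled symbols. Their weight is at most $K^{-7}$.

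Let $G$ be the set of live indices that are not spoiled, and call a set {\em good} if it is clean and contained in $G$. Every live index is in $\Sigma_0$. Any other symbol of $\Sigma_0$ is used with probability at least $p/4$, and only when $\Omega$ is not clean, so it is spoiled. Therefore
\begin{equation}\label{eq:G}
q\,|[m]\setminus G|\le K^{-6}\qquad\text{and}\qquad q\,|\Sigma_0\setminus G|\le K^{-6}.
\end{equation}

\begin{lemma}\label{lem:regress}
With high probability, $H_j=A_j$ for all $j\in G$. In that case $\Dec(Ax)=x$ for every $x\in\{0,\pm1\}^m$ with good support.
\end{lemma}

\begin{proof}
For $j\in G$, Claim~\ref{cl:clean} together with (\ref{eq:Z}) and (\ref{eq:G}) gives
\[
\Pr[j\in\Omega,\ \Omega\text{ good}]\ge\frac p2,\qquad\Pr[Z_j(Y)\ne0,\ \Omega\text{ not good}]\le\frac p{K^2}+\sum_{i\notin G}\Pr[i,j\in\Omega]\le\frac{2p}{K^2}.
\]
For $\delta\in\R^G$, let $\phi_\delta=|\ip\delta{Z(Y)}|$ if $\Omega$ is good, and $\phi_\delta=-|\ip\delta{Z(Y)}|$ otherwise. Given a good support, the average of $|\ip\delta X|$ over the signs is at least $\max_{j\in\Omega}|\delta_j|\ge\frac1k\sum_{j\in\Omega}|\delta_j|$. Hence
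\[
\E\phi_\delta\ge\Big(\frac p{2k}-\frac{2p}{K^2}\Big)\|\delta\|_1\ge\frac pK\|\delta\|_1 .
\]
On the unit sphere of $\ell_1$, the function $\delta\mapsto\phi_\delta$ is $1$-Lipschitz and bounded by $1$. This sphere has a $p/(4K)$-net of size $\exp(O(m\log m))$. By Hoeffding's inequality, with high probability the sum of $\phi_\delta$ over the $m^5$ samples is positive for every $\delta\ne0$.

Now let $\delta$ be a row of $H-A$, restricted to $G$, and subtract it from that row of $H$. The new row fits every good sample exactly. On any other sample its error grows by at most $|\ip\delta{Z(Y)}|$. So the objective falls by at least the sum of $\phi_\delta$, and optimality forces $\delta=0$. The last statement of the lemma follows from (\ref{eq:Z}).
\end{proof}

\subsection{Finding the Remaining Columns}

The encoder may know nothing about a column outside $G$. But such a column cancels in the difference of two samples that contain it with the same sign, and we can decode what is left. This is why clean sets were allowed to have $2k$ elements. We assume the conclusion of Lemma~\ref{lem:regress}.

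\begin{lemma}\label{lem:cand}
With high probability, every column $A_j$ is a candidate.
\end{lemma}

\begin{proof}
Condition on $X_j=X'_j=X''_j=1$, which has probability at least $p^3/8$. Let $S,S',S''$ be the three supports with $j$ removed. They are independent. For $|B|\le\ell_0$, summing Claim~\ref{cl:clean}(b) over the ways to split $B$ gives $\Pr[B\subseteq S\cup S']\le K^2q^{|B|}$. By (\ref{eq:G}), the set $S\cup S'$ is good except with probability $K^2(\eta+K^{-6})$, and the same holds for $S\cup S''$. Any two of the three sets meet with probability at most $kKq$.

So with probability at least $1/2$, both unions are good and the three sets are disjoint. The two decodings are then $X-X'$ and $X-X''$, so $z=X-e_j$ and $v=A_j$. Thus each of the $m^5$ triples produces $A_j$ with probability at least $p^3/16\ge m^{-4}$.
\end{proof}

\begin{lemma}\label{lem:accept}
With high probability, a candidate $v$ is accepted if and only if $v=\pm A_j$ for some $j$.
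\end{lemma}

\begin{proof}
Note that $N\ge m/(2K^5)$, so $N/K\ge\sqrt m$.

Let $v=A_j$; the case $v=-A_j$ is symmetric. With high probability at least $N$ of the samples have $X_j=1$. Reveal the first $N$ of these in order. By Claim~\ref{cl:clean}(b), the set $\Omega\setminus\{j\}$ fails to be good with probability at most $K(\eta+K^{-6})$, and it meets an earlier one with probability at most $NkKq\le1/K$. So with high probability at least $N/2$ samples have $\Dec(Y-v)=X-e_j$, with pairwise disjoint supports. Each of them either belongs to the maximal collection or meets the support of a member, and each member accounts for at most $2k$ of them. The collection therefore has at least $N/(4k)\ge N/K$ members.

Conversely, suppose that $v$ is accepted. By (\ref{eq:G}) we have $|\Sigma_0\setminus G|\le N/(2K)$. The decodings $z^{(s)}$ in the collection have disjoint supports, so at least $N/(2K)$ of them are supported in $G$. For each of these,
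\[
v=Y^{(s)}-Hz^{(s)}=A(X^{(s)}-z^{(s)}).
\]
The vectors $X^{(s)}-z^{(s)}$ are $3k$-sparse and $6k\le r$, so they all equal one vector $x\ne0$. At most $3k$ of the $z^{(s)}$ meet the support of $x$. Hence at least $N/(4K)$ samples $X^{(s)}$ agree with $x$ on its support.

On the other hand, the expected number of samples containing a given pair of indices is at most $\lceil4N/p\rceil q^2\le1$. By a Chernoff bound and a union bound, with high probability no pair lies in $N/(4K)$ samples. So $x$ has a single nonzero entry, which is $\pm1$, and $v=\pm A_j$ for some $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Run {\sc Encode}, {\sc MergeSymbols} and {\sc Recover}. By Theorems~\ref{thm:encode} and~\ref{thm:merge} and Lemmas~\ref{lem:regress}--\ref{lem:accept}, with probability at least $9/10$ the output is the set of columns of $A$, up to sign.

The encoder has at most $2m^2$ rules, and every parameter that affects the running time is bounded by a fixed power of $m$. Step 2 of {\sc Recover} is a linear program whose constraint matrix has entries in $\{0,\pm1\}$. Such a program can be solved exactly in a number of operations polynomial in its dimensions \cite{VY}. So the whole algorithm takes $m^{O(1)}$ samples and operations. If an erroneous test makes it exceed this bound, we stop it.
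\end{proof}

\section{Discussion}

Near-orthogonality is not what makes dictionary learning tractable: robust linear independence of small sets of columns suffices. The two algorithms use this property differently. The first learns $A$ without decoding any sample, and works at sparsities where decoding is impossible. The second learns to decode most samples before it knows a single column. Since Theorem~\ref{thm:power} does not mention sparsity, it also applies to other algorithms whose hypothesis is a well-conditioned Khatri--Rao power, such as those of \cite{GVX,ABGRV}.

Neither algorithm is practical as it stands, and three questions remain open. First, counting dimensions shows that the order in Theorem~\ref{thm:power} must in general be at least $\log m/\log r$, while our bound is exponential in this ratio. Second, Theorem~\ref{thm:two} is proved only for noiseless samples with $\pm1$ coefficients, and we do not know how to extend the merging step to continuous values. Third, when $k=m^{o(1)}$ our results need $r$ to be polynomially larger than $k$, and it would be interesting to know whether $r=2k$ is enough.

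\end{document}
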